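\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newenvironment{stm}[1]{\par\medskip\noindent{\bf #1}\ \ \itshape}{\par\medskip}
\newcommand{\I}{\mathbb I}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PI}{\mathcal P(\mathbb I)}
\newcommand{\e}{\varepsilon}
\newcommand{\bul}{\par\smallskip\noindent$\bullet$\ \ }

\begin{document}
\title{Dimension, products and Diophantine approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Khinchin's dichotomy for simultaneous approximation in $\R^d$ ($d\ge2$) holds for every product of $d$ measures on the line, each of Hausdorff dimension greater than $d/(d+1)$. No invariance, self-similarity or Fourier decay is assumed, and the threshold cannot be lowered.

For the same measures we identify the multiplicatively approximable points up to a null set. For ergodic, weak Renyi measures of the Gauss map this gives a series test.

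We also prove the divergence half of Gallagher's theorem for all products of ergodic, Gauss-invariant measures with positive entropy and finite Lyapunov exponent, however small their dimensions.
\end{abstract}
\maketitle
\tableofcontents

\section*{\S1 Introduction}

\subsection*{Measures and dimension}
Write $\I:=[0,1]\setminus\mathbb Q$, and $\PI$ for the Borel probabilities on $\I$. The {\it dimension} of $\mu\in\PI$ is
$$\dim\mu:=\inf\{\dim_HA:\ \mu(A)>0\}.$$
A finite measure $\nu$ is {\it $\delta$-Frostman} if $\nu(J)\ll|J|^\delta$ for intervals $J$. Such a measure has dimension at least $\delta$. Conversely, if $\dim\mu>\delta$, then $\mu$ has $\delta$-Frostman restrictions of mass arbitrarily close to $1$ (see \cite[\S10.1]{F2}).

\subsection*{Gauss-invariant measures}
Let $G(x)=\{1/x\}$ be the Gauss map, $a(x)=\lfloor1/x\rfloor$ and $a_n=a\circ G^{n-1}$. Let $p_n/q_n$ be the convergents of $x\in\I$. Following Aaronson and Nakada \cite{AN}, we call
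\bul $x\in\I$ {\it Diophantine} if $\|nx\|\gg_\e n^{-1-\e}$ for all $\e>0$, where $\|\cdot\|$ is the distance to $\Z$;
\bul a $G$-invariant $\mu\in\PI$ {\it weak Renyi} if $\mu(A\cap B)\ll\mu(A)\mu(B)$, uniformly in $n\geq2$, $A\in\sigma(a_1,\dots,a_n)$ and $B\in\sigma(a_{n+1},a_{n+2},\dots)$.

\smallskip
If $\mu$ is $G$-invariant and $\E_\mu(\log a)<\infty$, then $\mu$-a.e. point is Diophantine (\cite[\S4]{AN}).

\subsection*{Simultaneous approximation}
For $\psi:\N\to(0,\infty)$ let
$$W_d(\psi):=\{x\in\I^d:\ \max_i\|qx_i\|<\psi(q)\ \text{for infinitely many }q\}.$$
A probability on $\I^d$ is {\it Khinchin} if, for every non-increasing $\psi$, it gives $W_d(\psi)$ measure $0$ when $\sum\psi(q)^d<\infty$ and measure $1$ otherwise. Lebesgue measure has this property. Kleinbock, Lindenstrauss and Weiss \cite[\S10]{KLW} asked which fractal measures share it.

Gauss-invariant measures on the line usually do not. By \cite[Theorem 5.1]{AN}, which extends \cite[Theorem 6.1]{FSU}, if $\mu$ is ergodic, weak Renyi and doubling at $0$, with $\E_\mu(\log a)<\infty$, and if $q\psi(q)\downarrow0$, then the deciding series is
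$$\sum_q\tfrac1q\,\mu\big((0,q\psi(q))\big).$$
Moreover there are invariant measures of dimension arbitrarily close to $1$ carried by badly approximable numbers.

We show (Theorem 2.1) that for $d\ge2$, dimension alone is enough:
\bul {\it if $\dim\mu_i>\frac d{d+1}$ for all $i$, then $\mu_1\times\dots\times\mu_d$ is Khinchin.}

\smallskip\noindent
No smaller threshold will do (Remark 2.5).

Earlier results on fractal measures need either self-similarity or a strong Fourier hypothesis. After Khalil and Luethi \cite{KL}, B\'enard, He and Zhang \cite{BHZ1,BHZ2} proved that irreducible self-similar measures are Khinchin. See \cite{Sh} for their smooth images and \cite{AG} for weighted approximation on their products.

The closest work to ours is that of Chow and Yu \cite{CY}. They prove that a measure on $\R^d$, not necessarily a product, is Khinchin if its {\it Fourier $\ell^1$ dimension} exceeds $d-\frac{d-1}{d+1}$. They also prove Gallagher's theorem if, in addition, it is a product whose factors have Fourier $\ell^1$ dimension above $\frac d{d+1}$. On the line, Fourier $\ell^1$ dimension is at most $\dim\mu$, and a Frostman exponent $\delta$ guarantees only $\delta/2$. Unlike \cite{CY}, we do not treat inhomogeneous approximation.

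\subsection*{Multiplicative approximation}
From now on $d\ge2$. Let
$$W_d^\times(\psi):=\{x\in\I^d:\ \|qx_1\|\cdots\|qx_d\|<\psi(q)\ \text{for infinitely many }q\}.$$
For non-increasing $\psi$, Gallagher \cite{Ga} showed that this set is Lebesgue null or conull according as
$$\Gamma(\psi):=\sum_q\psi(q)(\log q)^{d-1}$$
is finite or infinite. His theorem says nothing about pairs of badly approximable numbers, which are the pairs that matter in Littlewood's conjecture. For each badly approximable $x$, Pollington and Velani \cite{PV} found a set of badly approximable $y$, of dimension $1$, with $q\|qx\|\|qy\|\le1/\log q$ infinitely often. See \cite{HSSZ} for later developments.

We show (Theorem 3.1) that
\bul {\it if each $\mu_i$ is $G$-invariant and ergodic, with positive entropy and $\E_{\mu_i}(\log a)<\infty$, and if $\Gamma(\psi)=\infty$, then $W_d^\times(\psi)$ has full product measure.}

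\smallskip\noindent
In particular $\varliminf q(\log q)^2\|qx\|\|qy\|=0$ for $\mu_1\times\mu_2$-a.e. $(x,y)$. No mixing is assumed.

\subsection*{A Gallagher-type dichotomy}
For arbitrary factors of dimension above $\frac d{d+1}$, and $q\psi(q)$ non-increasing, Theorem 4.1 determines $W_d^\times(\psi)$ up to a null set. Gallagher's law can fail only through large partial quotients of a single coordinate.

If the factors are also ergodic and weak Renyi, this becomes a zero-one law (Corollary 4.3). For $d=2$, with $L_i(t):=\E_{\mu_i}(a\wedge t)$, the deciding series is
$$\sum_q\psi(q)\Big(\log q+L_1\big(\tfrac1{q\psi(q)}\big)+L_2\big(\tfrac1{q\psi(q)}\big)\Big).$$

For invariant measures of dimension at most $\frac d{d+1}$ we prove only Theorem 3.1. The two dichotomies for their products are left open.

\subsection*{Notation and standard tools}
We write $q\sim Q$ for $Q\le q<2Q$, and $e(t)=e^{2\pi it}$. Measures on $\I$ are also regarded as measures on $\R/\Z$. The mass of $\nu$ is $|\nu|$, and $\widehat\nu(n):=\int e(nx)\,d\nu(x)$. If $|\nu|\le1$ and $X\ge1$, integration of a Fej\'er kernel against $\nu\times\nu$ gives
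\begin{equation}\tag{F}\label{F}
\sum_{|n|\le X}|\widehat\nu(n)|^2\ll X\sup_{|J|=1/X}\nu(J).
\end{equation}

Let $S_N$ be the partial sums of a sequence of non-negative random variables, with $\E S_N\to\infty$. By the Paley--Zygmund inequality,
\begin{equation}\tag{BC}\label{BC}
\E S_N^2\le(C+o(1))(\E S_N)^2\quad\Longrightarrow\quad P(S_N\to\infty)\ge1/C.
\end{equation}

Given $0<\theta<1$, choose $N$ with $(1+\theta)^{N-1}\ge1/\theta$ and sort the numbers $t\ge1$ by $\lfloor\log t/\log(1+\theta)\rfloor$ modulo $N$. We call the resulting finitely many sets {\it $\theta$-classes}. If $t\le t'$ lie in the same $\theta$-class, then
\begin{equation}\tag{C}\label{C}
t'\le(1+\theta)t\quad\text{or}\quad t\le\theta t'.
\end{equation}

We fix two smooth functions $h^\pm:\R\to[0,1]$. The function $h^+$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. The function $h^-$ is not identically zero and is supported in $(\frac12,1)$. We put $\widehat h(\xi):=\int h(t)e(-\xi t)\,dt$.

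\section*{\S2 Khinchin's dichotomy for product measures}

\begin{stm}{2.1 Theorem}
Let $d\ge2$ and let $\mu_1,\dots,\mu_d\in\PI$ satisfy $\dim\mu_i>\frac d{d+1}$. Then $\mu:=\mu_1\times\dots\times\mu_d$ is Khinchin.
\end{stm}

Fix $\delta$ with $\frac d{d+1}<\delta<\min_i\dim\mu_i$, and put
$$\omega:=\tfrac{d+1}d\,\delta-1\in(0,\tfrac1d).$$
The number $\theta\in(0,\frac1d)$ will be small in terms of $d$ and $\delta$. Implied constants may depend on $d,\delta,\theta$ and on Frostman constants. Constants written $C_d$ depend only on $d$. We write
\bul $A\lesssim B$ if $A\ll_\eta Q^\eta B$ for every $\eta>0$;
\bul $A\lessapprox B$ if $A\ll Q^{C_d\theta}B$.

\subsection*{One denominator}
Consider the $1$-periodic functions
$$f^+_{q,r}(x):=\sum_{p\in\Z}h^+\Big(\frac{x-p/q}r\Big),\qquad
f^-_{q,r}(x):=\sum_{\gcd(p,q)=1}h^-\Big(\frac{x-p/q}r\Big).$$
If $q\sim Q$ and $r\le1/Q$, then $f^+_{q,r}\ll1$ and $f^-_{q,r}\le1$.

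We expand in Fourier series and use the divisor bound, as in \cite{Yu,CY}. The difference is that we estimate the error in mean square over $q$, for which \eqref{F} suffices. A product measure supplies two errors to which the Cauchy--Schwarz inequality can be applied.

\begin{stm}{2.2 Lemma}
Let $\nu$ be $\delta$-Frostman with $|\nu|\le1$, and let $Q^{-7}\le r\le Q^{-1}$. Fix a sign, and for $q\sim Q$ write
$$\int f^\pm_{q,r}\,d\nu=m(q)+E(q),\qquad m(q):=|\nu|\int_0^1f^\pm_{q,r}(x)\,dx.$$
Then
$$m(q)\ll Qr,\qquad m(q)+|E(q)|\ll\min(1,Qr^\delta),\qquad\sum_{q\sim Q}|E(q)|^2\lesssim Qr^\delta.$$
\end{stm}

\begin{proof}
The function $f^\pm_{q,r}$ is bounded and is supported in $q$ arcs of length $O(r)$. This gives the first two estimates.

With $h=h^\pm$, its $n$-th Fourier coefficient is $r\widehat h(rn)$ times either $q1_{q|n}$ or a Ramanujan sum. Both have modulus at most $\gcd(q,n)$. Hence
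$$|E(q)|\le\sum_{g|q}gr\sum_{k\ne0}|\widehat h(grk)|\,|\widehat\nu(gk)|.$$
We have $\sum_{k\ne0}|\widehat h(tk)|\ll1/t$ for $t>0$. So by Cauchy--Schwarz and the divisor bound,
$$|E(q)|^2\lesssim\sum_{g|q}gr\sum_{k\ne0}|\widehat h(grk)|\,|\widehat\nu(gk)|^2.$$
Each $g$ divides at most $2Q/g$ of the integers $q\sim Q$. Therefore
$$\sum_{q\sim Q}|E(q)|^2\lesssim Qr\sum_{n\ne0}\#\{g\geq1:g|n\}\,|\widehat h(rn)|\,|\widehat\nu(n)|^2\lesssim Qr\cdot r^{\delta-1},$$
by the divisor bound, \eqref{F} and the rapid decay of $\widehat h$.
\end{proof}

Call $r$ {\it balanced at $Q$} if $Q^{-\theta}\le rQ^{1+1/d}\le Q^\theta$. In that case $Qr\lessapprox Q^{-1/d}$ and $Qr^\delta\lessapprox Q^{-\omega}$.

Let $r_1,\dots,r_d$ be balanced at $Q$, and let $\nu_1,\dots,\nu_d$ be $\delta$-Frostman of mass at most $1$. We claim that
\begin{equation}\tag{M1}\label{M1}
\Big|\sum_{q\sim Q}\prod_i\int f^\pm_{q,r_i}\,d\nu_i-\sum_{q\sim Q}\prod_i\Big(|\nu_i|\int_0^1f^\pm_{q,r_i}\,dx\Big)\Big|\lessapprox Q^{-\omega/2}.
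\end{equation}
To see this, expand $\prod_i(m_i+E_i)$ and sum over $q$ using Cauchy--Schwarz. A term containing at least two of the $E_i$ contributes $\lessapprox Q^{-\omega}$, since its other factors are bounded. A term containing exactly one contributes
$$\lessapprox Q^{1/2}\,Q^{-\omega/2}\,Q^{-(d-1)/d}\le Q^{-\omega/2}.$$

\subsection*{Two denominators}
We use the large sieve inequality \cite{MV} in the following form. If $\alpha$ runs over fractions that are distinct modulo $1$ and have denominators at most $S$, then
\begin{equation}\tag{LS}\label{LS}
\sum_\alpha\Big|\sum_{|n|\le N}b(n)e(n\alpha)\Big|^2\le(2N+1+S^2)\sum_{|n|\le N}|b(n)|^2.
\end{equation}

The main term in the next lemma is the overlap bound of Duffin and Schaeffer \cite{DS} for Lebesgue measure.

\begin{stm}{2.3 Lemma}
Let $\nu\in\PI$ be $\delta$-Frostman and let $Q\le Q'\le Q^{1+\theta}$. Let $r,r'$ be balanced at $Q,Q'$ respectively. For $q\sim Q$ and $q'\sim Q'$ with $q\ne q'$, there are real numbers $m(q,q')$ and $E(q,q')$ such that
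$$\int f^-_{q,r}f^-_{q',r'}\,d\nu\le m(q,q')+E(q,q'),\qquad0\le m(q,q')\le32\,QQ'rr',$$
and
$$|E(q,q')|\lessapprox Q^{-1/d-\omega},\qquad\sum_{q\ne q'}|E(q,q')|^2\lessapprox Q^{1-2/d-\omega}.$$
\end{stm}

\begin{proof}
We use only $Q\lessapprox Q'\lessapprox Q$, so by symmetry we may assume $r'\le r$. Put $h:=h^-$ and $H:=8QQ'r$. Then
$$H\lessapprox Q^{1-1/d},\qquad r'\lessapprox Q^{-1-1/d},\qquad(r')^\delta\lessapprox Q^{-1-\omega},\qquad H/r'\lessapprox Q^2.$$

Write $q=gs$ and $q'=gs'$ with $g=\gcd(q,q')$, and let $\bar s$ be an inverse of $s$ modulo $s'$. Suppose that the bumps attached to the reduced fractions $p/q$ and $p'/q'$ overlap. These fractions are distinct, so $0<|p'q-pq'|\le H$. Hence $p'\equiv l\bar s\pmod{s'}$ for some integer $l$ with $0<|l|\le H/g$. Since $f^-_{q,r}\le1$, Poisson summation gives
\begin{align*}
f^-_{q,r}(x)f^-_{q',r'}(x)&\le\sum_{0<|l|\le H/g}\ \sum_{p'\equiv l\bar s\ (s')}h\Big(\frac{x-p'/q'}{r'}\Big)\\
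&=gr'\sum_{0<|l|\le H/g}\ \sum_{k\in\Z}\widehat h(gr'k)\,e(gkx)\,e(-kl\bar s/s').
\end{align*}
Integrate against $\nu$. Let $m(q,q')$ be the contribution of $k=0$ and $E(q,q')$ the rest. Then
$$0\le m(q,q')\le2Hr'\widehat h(0)\le32QQ'rr'.$$
Modulo $1$ the majorant is a sum of at most $2H$ bumps of width at most $r'$. So $|E(q,q')|\ll H(r')^\delta\lessapprox Q^{-1/d-\omega}$.

For the mean square, fix $g$. The terms with $|k|>K:=Q^\theta/(gr')$ contribute $O(Q^{-3})$ to $E(q,q')$, which is negligible. The remaining terms add up to
$$gr'\sum_nb_g(n)\,e(-n\bar s/s'),\qquad
b_g(n):=\sum_{\substack{kl=n\\0<|k|\le K,\ 0<|l|\le H/g}}\widehat h(gr'k)\,\widehat\nu(gk).$$
The sequence $b_g$ does not depend on $s$ or $s'$. It is supported on $|n|\le KH/g\lessapprox(Q/g)^2$. By the divisor bound and \eqref{F},
$$\sum_n|b_g(n)|^2\lessapprox\frac Hg\sum_{|k|\le K}|\widehat\nu(gk)|^2\lessapprox\frac Hg\,(r')^{\delta-1}.$$
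The fractions $\bar s/s'$ are reduced and have denominators below $2Q'/g$. Each of them, taken modulo $1$, determines $s'$ and the residue of $s$ modulo $s'$. It therefore arises from at most $1+Q/Q'\lessapprox1$ pairs $(s,s')$. By \eqref{LS}, the pairs with $\gcd(q,q')=g$ contribute
$$\lessapprox(gr')^2\Big(\frac Qg\Big)^2\,\frac Hg\,(r')^{\delta-1}=\frac{Q^2H(r')^{1+\delta}}g\lessapprox\frac{Q^{1-2/d-\omega}}g$$
to the mean square. Now sum over $g<2Q$.
\end{proof}

Let $Q\le Q'\le Q^{1+\theta}$, let $r_i,r_i'$ be balanced at $Q,Q'$, and let $\nu_i\in\PI$ be $\delta$-Frostman. Then
\begin{equation}\tag{M2}\label{M2}
\sum_{\substack{q\sim Q,\ q'\sim Q'\\q\ne q'}}\prod_i\int f^-_{q,r_i}f^-_{q',r_i'}\,d\nu_i\le32^d(QQ')^{d+1}\prod_ir_ir_i'+O(Q^{C_d\theta-\omega/2}).
\end{equation}
Indeed, expand $\prod_i(m_i+E_i)$ as before. Here $m_i\lessapprox Q^{-2/d}$ and $|E_i|\lessapprox Q^{-1/d}$. A term containing at least two of the $E_i$ contributes
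$$\lessapprox Q^{1-2/d-\omega}\,Q^{-(d-2)/d}=Q^{-\omega}.$$
A term containing exactly one contributes
$$\lessapprox Q\cdot Q^{1/2-1/d-\omega/2}\,Q^{-2(d-1)/d}=Q^{1/d-1/2-\omega/2}\le Q^{-\omega/2}.$$

\subsection*{Systems of boxes}
The following lemma will serve for both simultaneous and multiplicative approximation.

\begin{stm}{2.4 Main Lemma}
Let $\mu$ be as in Theorem 2.1 and let $\theta$ be small enough. For each $j\ge1$ let $R_j$ be a set, possibly empty, of at most $2^{\theta j}$ vectors $r=(r_1,\dots,r_d)$ whose entries are balanced at $2^j$. Suppose that

{\rm(i)} for each $j$, the boxes $\prod_i(r_i/2,r_i)$ with $r\in R_j$ are disjoint;

{\rm(ii)} $\sum_jc_j=\infty$, where $c_j:=2^{j(d+1)}\sum_{r\in R_j}r_1\cdots r_d$.

\noindent Then for $\mu$-a.e. $x$ there are infinitely many $j$ for which some $q\sim2^j$ and some $r\in R_j$ satisfy $\|qx_i\|<qr_i$ for all $i$.
\end{stm}

\begin{proof}
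Let $W$ be the set of $x$ satisfying the conclusion. Let $\nu=\nu_1\times\dots\times\nu_d$ be any product of $\delta$-Frostman probabilities, with expectation $\E$. We first show that $\nu(W)\ge1/C_d$. Put
$$Z_j(x):=\sum_{q\sim2^j}\ \sum_{r\in R_j}\ \prod_if^-_{q,r_i}(x_i),$$
so that $\sum_jZ_j(x)=\infty$ implies $x\in W$. By (i), the sum over $r$ is at most $1$ for each $q$.

Let $z_j$ be the Lebesgue integral of $Z_j$ over $[0,1]^d$. Euler's function satisfies $\sum_{q\sim Q}\varphi(q)^d\gg_dQ^{d+1}$, so $c_j\le C_dz_j$. By \eqref{M1},
$$\E Z_j=z_j+O(2^{-\omega j/3}).$$

Suppose that $j\le j'\le(1+\theta)j$. The terms of $\E(Z_jZ_{j'})$ with $q=q'$ occur only if $j=j'$, and contribute at most $\E Z_j$. So by \eqref{M2},
$$\E(Z_jZ_{j'})\le32^dc_jc_{j'}+1_{j=j'}\,\E Z_j+O(2^{-\omega j/3}).$$

Suppose that $j\le\theta j'$. For $q\sim2^j$ and $r\in R_j$, the measure $f^-_{q,r_i}\nu_i$ is dominated by $\nu_i$, so it is Frostman with the same constant. Apply \eqref{M1} at $2^{j'}$ to these measures, and sum over the at most $2^{2\theta j'}$ choices of $(q,r)$. This gives
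$$\E(Z_jZ_{j'})=z_{j'}\,\E Z_j+O(2^{-\omega j'/4}).$$

By (ii), $\sum c_j$ diverges along some $\theta$-class. Let $S_N$ be the sum of the $Z_j$ with $j\le N$ in that class. By \eqref{C}, each pair of indices falls into one of the two cases above, and the errors are summable over all such pairs. Hence $\E S_N\to\infty$ and
$$\E S_N^2\le C_d(\E S_N)^2+O(1+\E S_N).$$
By \eqref{BC}, $\nu(W)\ge1/C_d$. This bound does not depend on the Frostman constants.

If $D$ is a dyadic cube with $\nu(D)>0$, then $\nu(\cdot\,|D)$ is again a product of $\delta$-Frostman probabilities. So $\nu(W|D)\ge1/C_d$ for all such $D$, and martingale convergence gives $\nu(W)=1$. Finally, take the $\nu_i$ to be normalized restrictions of the $\mu_i$ to sets of measure close to $1$.
\end{proof}

\begin{proof}[Proof of Theorem 2.1]
Let $Q=2^j$.

Suppose that $\sum\psi(q)^d<\infty$. We may replace $\psi(q)$ by $\max(\psi(q),q^{-1/d-\theta})$. By monotonicity $\psi(Q)\le Q^{-1/d}$ for large $j$, so $r:=\psi(Q)/Q$ is balanced at $Q$. If $q\sim Q$ and $\|qx\|<\psi(q)$, then $f^+_{q,r}(x)\ge1$. Let $\nu$ be a product of $\delta$-Frostman restrictions of the $\mu_i$. By \eqref{M1},
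$$\sum_{q\sim Q}\nu\big(\max_i\|qx_i\|<\psi(q)\big)\ll Q\psi(Q)^d+Q^{-\omega/3}.$$
This is summable in $j$. So $W_d(\psi)$ is null for each such $\nu$, and hence for $\mu$.

Suppose that $\sum\psi(q)^d=\infty$. If $j$ is large and $\psi(2Q)\ge Q^{-1/d-\theta/2}$, let $R_j$ consist of the single vector all of whose entries are $\min(\psi(2Q),Q^{-1/d})/(2Q)$. Then $c_j=2^{-d}\min(1,Q\psi(2Q)^d)$. For all other $j$ let $R_j=\emptyset$. These other $j$ make a finite contribution to the divergent series $\sum_jQ\psi(2Q)^d$, so $\sum c_j=\infty$. Since $qr_i\le\psi(q)$ for $q\sim Q$, the Main Lemma gives $\mu(W_d(\psi))=1$.
\end{proof}

\noindent{\bf 2.5 Remark}\ \ The threshold is sharp. Let $0<s<\frac d{d+1}$ and let the integers $n_k$ increase rapidly. The set
$$A:=\{x\in[0,1]:\ \|n_kx\|\le n_k^{1-1/s}\ \text{for all }k\}$$
has Hausdorff dimension $s$ (\cite[Example 4.7]{F1}). By Frostman's lemma it carries measures $\mu_1\in\PI$ of dimension arbitrarily close to $s$. For $\psi(q)=2q^{1-1/s}$ we have $\sum\psi(q)^d<\infty$, and yet $\mu_1^{\times d}(W_d(\psi))=1$.

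Frostman's lemma and Theorem 2.1 also show that the badly approximable vectors in $\R^d$ contain no product of $d$ Borel subsets of $\R$, each of dimension greater than $\frac d{d+1}$.

\section*{\S3 Multiplicative approximation for ergodic processes of partial quotients}

\begin{stm}{3.1 Theorem}
Let $d\ge2$ and let $\mu_1,\dots,\mu_d\in\PI$ be $G$-invariant and ergodic, with positive entropy and $\E_{\mu_i}(\log a)<\infty$. If $\psi$ is non-increasing and $\Gamma(\psi)=\infty$, then
$$(\mu_1\times\dots\times\mu_d)(W_d^\times(\psi))=1.$$
\end{stm}

Pollington and Velani \cite{PV} test $y$ along the convergents of $x$, using a measure with Fourier decay. We test along small Bohr sets of $x$, as was done for Lebesgue measure in \cite{Ch}. Fourier decay is replaced by decay outside a sparse set of frequencies, which the Bohr sets of a typical $x$ avoid.

\subsection*{Flat measures}
Call a finite measure $\nu$ {\it flat} if for every $\e>0$ there is $\eta>0$ with
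$$\#\{|n|\le X:\ |\widehat\nu(n)|>X^{-\eta}\}\ll X^\e\qquad(X\ge1).$$
This property is unaffected by normalization. It is known under various non-concentration hypotheses (\cite{RS,Kh}). We need a version whose hypothesis is supplied by the ergodic theorem. The idea of studying a sum of many independent copies one scale at a time is Hochman's \cite{Ho}.

We use the Kolmogorov--Rogozin inequality \cite{Ro}. Consider a sum of independent random variables, $n$ of which give mass at most $\frac12$ to every interval of length $\ell$. The inequality says that the sum gives mass $O(n^{-1/2})$ to every such interval, with an absolute constant.

\begin{stm}{3.2 Lemma}
Let $\xi$ be a $[0,1]$-valued random variable and $(\mathcal F_j)_{j\ge0}$ a filtration. Suppose that the conditional law $\kappa_j$ of $\xi$ given $\mathcal F_j$ is a.s. supported in an interval of length $2^{-j}$. Call $j$ {\rm $\lambda$-bad} if $\kappa_j(J)>\frac12$ for some interval $J$ of length $\lambda2^{-j}$.

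Suppose that, a.s., the upper density of the $\lambda$-bad $j$ tends to $0$ as $\lambda\downarrow0$. Then there are events $A$, of probability arbitrarily close to $1$, for which $\nu:=P(A\cap[\xi\in\cdot\,])$ is flat.
\end{stm}

\begin{proof}
By Egorov's theorem we can choose $A$ with the following property. For every $\beta>0$ there are $\lambda$ and $n_0$ such that, on $A$, at most $\beta n/2$ of the indices $j<n$ are $\lambda$-bad whenever $n\ge n_0$. Fix $\beta<\frac1{10}$ and its $\lambda$. Let $D>1/\beta$ be an integer, large in terms of $\beta$ and $\lambda$, and put $k:=4^D$.

Take $k$ independent copies of the filtered space, with product filtration $(\mathcal G_j)$. Put $S:=\xi_1+\dots+\xi_k$ and $S_j:=\E(S|\mathcal G_j)$, so that $|S-S_j|\le k2^{-j}$. Call $j$
\bul {\it good} if it is $\lambda$-bad for at most half of the copies;
\bul {\it tame} if $|S_{j+D}-S_j|\le k^{1/2+\beta}2^{-j}$.

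\smallskip\noindent
These events belong to $\mathcal G_j$ and $\mathcal G_{j+D}$ respectively. If $j$ is tame, then $|S-S_j|\le2k^{1/2+\beta}2^{-j}$.

Given $\mathcal G_j$, the variable $S_{j+D}$ is a sum of $k$ independent terms, each confined to an interval of length $2^{-j}$. By Chebyshev's inequality,
$$P(j\text{ is not tame}\,|\,\mathcal G_j)\le k^{-2\beta}.$$
The $i$-th term is within $2^{-j-D}\le\lambda2^{-j}/4$ of $\xi_i$. So if $j$ is good, at least $k/2$ of the terms give mass at most $\frac12$ to every interval of length $\lambda2^{-j}/2$. For $y\in\R$ define
$$B_j:=\big[\,j\text{ is good and }|S_{j+D}-y|\le3k^\beta2^{-j}\,\big]\in\mathcal G_{j+D}.$$
The Kolmogorov--Rogozin inequality bounds $P(B_j|\mathcal G_j)$ by $O(\lambda^{-1}k^{\beta-1/2})$. Since $D$ is large,
$$P(B_j\,|\,\mathcal G_j)\le k^{2\beta-1/2}.$$

Let $N$ be large and $X:=2^{ND}=k^{N/2}$. Split $\{0,\dots,ND-1\}$ into its $D$ residue classes modulo $D$. Let $U$ be the event that some residue class has more than $\beta N$ indices which are not tame. Taking a union over subsets and conditioning successively,
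$$P(U)\le D2^Nk^{-2\beta^2N}\le D2^{-N}=DX^{-1/D}.$$

Suppose that $A^k\setminus U$ occurs and that $|S-y|\le1/X$. At most $\beta ND$ of the indices $j<ND$ fail to be good, so some residue class contains at most $\beta N$ of them. That class contains at least $(1-2\beta)N-1$ indices $j$ such that $j$ is good and $j+D$ is tame. For each of these,
$$|S_{j+D}-y|\le2k^{1/2+\beta}2^{-j-D}+1/X\le3k^\beta2^{-j},$$
so $B_j$ occurs. Conditioning successively again,
$$P\big((A^k\setminus U)\cap[|S-y|\le1/X]\big)\le D2^Nk^{(2\beta-\frac12)((1-2\beta)N-1)}\ll_DX^{-1+7\beta}.$$

Thus the convolution power $\nu^{*k}$ on $\R/\Z$ can be written as $\sigma+\sigma'$, where $|\sigma'|\le DX^{-1/D}$ and $\sigma(J)\ll_DX^{-1+7\beta}$ for arcs of length $1/X$. Put $\eta:=1/(2kD)$. If $|\widehat\nu(n)|>X^{-\eta}$ and $X$ is large, then $|\widehat\sigma(n)|\ge\frac12X^{-1/(2D)}$. By \eqref{F}, this happens for $O(X^{7\beta+1/D})=O(X^{8\beta})$ of the integers $|n|\le X$. A general $X$ can be rounded up to a power of $2^D$.
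\end{proof}

\begin{stm}{3.3 Proposition}
Let $\mu\in\PI$ be $G$-invariant and ergodic, with positive entropy and $\E_\mu(\log a)<\infty$. Then there are flat measures $\nu\le\mu$ with $|\nu|$ arbitrarily close to $1$.
\end{stm}

\begin{proof}
Extend $(a_n)_{n\ge1}$ to a two-sided, ergodic, stationary process on $\N^\Z$, with shift $T$. Put $\xi:=[0;a_1,a_2,\dots]$ and $\mathcal A_n:=\sigma(a_i:i\le n)$. Let $\pi_w$ ($w\in\N^\Z$) be the conditional law of $\xi$ given $\mathcal A_0$.

First, $\pi_w$ is a.s. non-atomic. Let $\rho(w)$ be the conditional probability, given $\mathcal A_0$, of the observed value $a_1(w)$. Since $\E\log a<\infty$, the generator $a_1$ has finite entropy, and the entropy of $\mu$ is $\E(-\log\rho)>0$. By the ergodic theorem,
$$\pi_w(\{\xi(w)\})=\prod_{n\ge0}\rho(T^nw)=0\quad\text{a.s.}$$
Taking expectations gives $\E\sum_y\pi_w(\{y\})^2=0$.

Let $\gamma_n(y):=\frac{p_n+p_{n-1}y}{q_n+q_{n-1}y}$ and $I_n:=\gamma_n[0,1]$. The conditional law of $\xi$ given $\mathcal A_n$ is the image of $\pi_{T^nw}$ under $\gamma_n$. From $|I_n|^{-1}=q_n(q_n+q_{n-1})$ we get
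$$|\gamma_n'|\ge\tfrac12|I_n|,\qquad\tfrac1{6a_n^2}|I_{n-1}|\le|I_n|\le\tfrac12|I_{n-1}|.$$
Define the stopping times $n_j:=\min\{n\geq0:|I_n|\le2^{-j}\}\le j$, and let $\mathcal F_j:=\mathcal A_{n_j}$.

If $n_j=n\ge1$, then $|I_n|\le2^{-j}<6a_n^2|I_n|$. So there are at most $1+\log_2(6a_n^2)$ such $j$. If one of them is $\lambda$-bad, then $T^nw$ belongs to
$$\Omega_\lambda:=\{w:\ \pi_w(J)>\tfrac12\text{ for some interval $J$ of length }12\lambda a_0^2\}.$$
By the ergodic theorem, the upper density of the $\lambda$-bad $j$ is a.s. at most
$$\E\big((1+\log_2(6a_0^2))1_{\Omega_\lambda}\big).$$
As $\lambda\downarrow0$, the sets $\Omega_\lambda$ decrease to a null set, so this bound tends to $0$. Lemma 3.2 applies.
\end{proof}

\subsection*{Resonance}
Let $0<\theta<1$. We say that $x\in\I$ is {\it $\theta$-nonresonant} for $\nu$ if, for all large $n$ and all $m\in\Z$,
\begin{equation}\tag{NR}\label{NR}
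\|nx\|<n^{\theta-1}\ \ \&\ \ |m-n|\le n^\theta\quad\Longrightarrow\quad|\widehat\nu(m)|\le n^{-\theta}.
\end{equation}
The property persists when $\theta$ is decreased.

\begin{stm}{3.4 Lemma}
Suppose that $\nu,\nu'\in\PI$ are both flat, or both $\delta$-Frostman with $\delta>\frac23$. Then, for some $\theta>0$, $\nu$-a.e. $x$ is $\theta$-nonresonant for $\nu'$.
\end{stm}

\begin{proof}
Let $R$ be the set of $n\geq1$ for which some $m$ with $|m-n|\le n^\theta$ has $|\widehat{\nu'}(m)|>n^{-\theta}$. Then
$$\#\{n\in R:\ n\sim X\}\ll X^\theta\,\#\{|m|\le4X:\ |\widehat{\nu'}(m)|>(4X)^{-\theta}\}.$$
By the Borel--Cantelli lemma it suffices to show that $\sum_{n\in R}\nu(\|nx\|<n^{\theta-1})<\infty$.

In the Frostman case there are $O(X^{1-\delta+3\theta})$ terms with $n\sim X$, by \eqref{F}. Each is $O(X^{1-2\delta+\theta})$. So it is enough to take $4\theta<3\delta-2$.

In the flat case, majorize by a Fej\'er kernel and use the flatness of $\nu$ with $X=n^{3/2}$ and $\e=\frac16$. This gives
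$$\nu(\|nx\|<n^{-1/2})\ll n^{-1/2}\sum_{|k|\le\sqrt n}|\widehat\nu(kn)|\ll n^{-\kappa}$$
for some $\kappa>0$. By the flatness of $\nu'$, we can choose $\theta\le\frac12$ so that there are $O(X^{\kappa/2})$ terms with $n\sim X$.
\end{proof}

\subsection*{Primitive denominators}
Call $q$ {\it primitive} for $x$ if it is coprime to the integer nearest to $qx$. Distinct fractions with denominators $q\sim Q$ are at least $1/(4Q^2)$ apart. Hence
\begin{equation}\tag{P}\label{P}
\#\{q\sim Q\text{ primitive for }x:\ \|qx\|<\rho\}\le8Q\rho+1.
\end{equation}

Let $V(t)$ be the volume of $\{u\in[0,1]^{d-1}:u_1\cdots u_{d-1}<t\}$. It is non-decreasing, equals $1$ for $t\ge1$, and is comparable to $t(1+\log\frac1t)^{d-2}$ for $t\le1$. In particular
\begin{equation}\tag{V}\label{V}
V(2t)\ll V(t)\quad(t>0),\qquad V(t/m)\ll m^{-3/4}V(t)\quad(t\le1\le m).
\end{equation}

\begin{stm}{3.5 Lemma}
Let $x\in\I$ satisfy $\|nx\|\gg n^{-2}$ and be $\theta$-nonresonant for each of $\nu_2,\dots,\nu_d\in\PI$. Put $\tau:=\theta/30$ and
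$$\mathcal N:=\{q\ge3\text{ primitive for }x:\ \|qx\|<q^{\tau-1}\}.$$
Let $t_q>0$ satisfy $\sum_{q\in\mathcal N}V(t_q)=\infty$. Then for $\nu_2\times\dots\times\nu_d$-a.e. $y$,
$$\|qy_2\|\cdots\|qy_d\|<t_q\quad\text{for infinitely many }q\in\mathcal N.$$
\end{stm}

\begin{proof}
By \eqref{P}, $\mathcal N$ has $O(Q^\tau)$ elements below $Q$. We may assume $t_q\le1$. We may discard the $q$ with $t_q<q^{-2\tau}$, since they make a finite contribution to the series. We may also keep only those $q$ for which $\log q$ lies in one suitable $\tau$-class. All $q,q'$ below belong to the remaining set.

\smallskip
{\it Frequencies.} Let $\nu$ be one of the $\nu_i$, and let $q<q'$ with $q'$ large. We claim that
\begin{equation}\tag{$*$}\label{star}
|\widehat\nu(kq+k'q')|\le(q')^{-\theta/3}\qquad\text{if }|k|,|k'|\le(q')^{3\tau}\text{ and }k'\ne0.
\end{equation}
By \eqref{C}, either $q\le(q')^\tau$ or $q'\le q^{1+\tau}$.

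Suppose that $k=0$ or $q\le(q')^\tau$. Put $n:=|k'|q'$. Then $\|nx\|\le(q')^{4\tau-1}<n^{\theta-1}$ and $|kq|\le(q')^{4\tau}\le n^\theta$. So \eqref{star} follows from \eqref{NR}.

Suppose that $q'\le q^{1+\tau}$. Put $n:=kq+k'q'$, and let $p,p'$ be the integers nearest to $qx,q'x$. Then
$$|n|\le2(q')^{1+3\tau},\qquad|nx-(kp+k'p')|\le2(q')^{5\tau-1}.$$
If $n=0$, this forces $kp+k'p'=0$, whence $p/q=p'/q'$. That is impossible, since $q\neq q'$ are both primitive. So $n\ne0$, and $\|nx\|\gg n^{-2}$ gives $|n|\ge(q')^{1/3}$. Also $\|nx\|<|n|^{\theta-1}$, because $\theta>8\tau$. Again \eqref{star} follows from \eqref{NR}.

\smallskip
{\it Test functions.} For $0<\e\le1$ let $g_\e(t):=\sum_{p\in\Z}h^-((t-p)/\e)$, and let $\bar g_\e$ be its Lebesgue mean. The Fourier coefficients of $g_\e$ have bounded $\ell^1$ norm. If $\e\ge\frac12(q')^{-2\tau}$, those with $|k|>(q')^{3\tau}$ have $\ell^1$ norm $O(1/q')$. So for $\e,\e'$ in this range, \eqref{star} gives
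\begin{align*}
\int g_{\e'}(q'y)\,d\nu(y)&=\bar g_{\e'}+O((q')^{-\theta/3}),\\
\int g_\e(qy)g_{\e'}(q'y)\,d\nu(y)&=\bar g_{\e'}\int g_\e(qy)\,d\nu(y)+O((q')^{-\theta/3}).
\end{align*}

Define
$$u_q(y):=\sum g_{\e_2}(qy_2)\cdots g_{\e_d}(qy_d),$$
where the sum is over $\e_i\in\{1,\frac12,\frac14,\dots\}$ with $t_q/2<\e_2\cdots\e_d\le t_q$. There are $O((\log q)^{d-2})$ summands, and their supports are disjoint. So $0\le u_q\le1$. The Lebesgue mean $\bar u_q$ is comparable to $V(t_q)$, and $u_q(y)>0$ implies $\prod_i\|qy_i\|<t_q$.

Multiplying the two estimates above over the coordinates, we get, with respect to $\nu_2\times\dots\times\nu_d$,
$$\E u_{q'}=\bar u_{q'}+O((q')^{-\theta/4}),\qquad\operatorname{Cov}(u_q,u_{q'})=O((q')^{-\theta/4})\quad(q<q').$$
These errors are summable over all pairs, because $2\tau<\theta/4$. Hence the partial sums $S_N$ of $\sum u_q$ satisfy $\E S_N\to\infty$ and $\operatorname{Var}S_N\le\E S_N+O(1)$. Now apply \eqref{BC} with $C=1$.
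\end{proof}

\begin{proof}[Proof of Theorem 3.1]
By Proposition 3.3, it suffices to prove the theorem for flat probabilities $\nu_i$ that are absolutely continuous with respect to the $\mu_i$. By Lemma 3.4 there is $\theta>0$ such that $\nu_1$-a.e. $x$ is Diophantine and $\theta$-nonresonant for $\nu_2,\dots,\nu_d$. By Lemma 3.5 and Fubini's theorem, it remains to show for such $x$ that
$$\sum_{q\in\mathcal N}V\big(\psi(q)/\|qx\|\big)=\infty.$$

Let $Q=2^j$ be large, and let $\rho$ be a power of $2$ with $Q^{\tau/2-1}\le\rho\le\frac14Q^{\tau-1}$. Put $t_0:=\sqrt{Q\rho}\ge Q^{\tau/4}$. The coprime pairs $(q,p)$ with $q\sim Q$ and $\rho\le qx-p<2\rho$ correspond to the primitive points in $[t_0,2t_0)^2$ of the unimodular lattice
$$\big\{\big(n\sqrt{\rho/Q},\ (nx-p)\sqrt{Q/\rho}\big):\ n,p\in\Z\big\}.$$
Since $x$ is Diophantine, the length $\ell$ of a shortest non-zero vector satisfies $Q^{-o(1)}\le\ell\ll1$. The square $[t,2t)^2$ contains $t^2+O(t/\ell)$ lattice points if $t\ge\ell/3$, and none if $0<t<\ell/3$. By M\"obius inversion, the number of primitive points is
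$$\tfrac6{\pi^2}t_0^2+O\big(\tfrac{t_0}\ell\log\tfrac{t_0}\ell\big)\ge\tfrac12Q\rho.$$

Each of these gives an element $q\in\mathcal N$. With $c:=\min(1,Q\psi(2Q))$, it satisfies
$$V\Big(\frac{\psi(q)}{\|qx\|}\Big)\ge V\Big(\frac c{2Q\rho}\Big)\gg\frac{c\,j^{d-2}}{Q\rho}.$$
There are $\gg j$ choices of $\rho$. So the terms with $q\sim2^j$ contribute $\gg j^{d-1}\min(1,2^j\psi(2^{j+1}))$. The sum over $j$ diverges because $\Gamma(\psi)=\infty$.
\end{proof}

\section*{\S4 Gallagher's dichotomy for product measures}

For $x\in\I$ define
$$T_\psi(x):=\sum_{k\ge1}V\big(\psi(q_k(x))\,q_{k+1}(x)\big).$$
When $d=2$, this is finite if and only if $\sum_k\psi(q_k)q_{k+1}<\infty$.

\begin{stm}{4.1 Theorem}
Let $d\ge2$, let $\mu_1,\dots,\mu_d\in\PI$ satisfy $\dim\mu_i>\frac d{d+1}$, and let $\mu$ be their product.

{\rm(i)} If $\psi$ is non-increasing and $\Gamma(\psi)=\infty$, then $\mu(W^\times_d(\psi))=1$.

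{\rm(ii)} If $q\psi(q)$ is non-increasing and $\Gamma(\psi)<\infty$, then
$$W_d^\times(\psi)=\bigcup_{i=1}^d\{x\in\I^d:\ T_\psi(x_i)=\infty\}\quad\text{mod }\mu.$$
\end{stm}

For (ii) we need an estimate, of the kind studied in \cite{BHV}, for
$$S_\psi(x):=\sum_{q\ge1}V\big(\psi(q)/\|qx\|\big).$$

\begin{stm}{4.2 Lemma}
Suppose that $q\psi(q)$ is non-increasing, $\Gamma(\psi)<\infty$ and $T_\psi(x)<\infty$. Then $S_\psi(x)<\infty$.
\end{stm}

\begin{proof}
Put $t_q:=\psi(q)/\|qx\|$. Every $q$ can be written as $ms$, where $s$ is primitive for $x$ and $\|qx\|=m\|sx\|$. Then $t_q\le t_s/m^2$. By \eqref{V}, $\sum_mV(t/m^2)$ is always finite, and is $O(V(t))$ if $t\le1$. So it suffices to show that $\sum V(t_s)$ converges, where $s$ runs over the primitive denominators.

If $\|sx\|<1/(2s)$, then $s=q_k$ for some $k$, by Legendre's theorem. Apart from finitely many exceptions, $\|q_kx\|>1/(2q_{k+1})$. These $s$ therefore make a finite contribution, since $T_\psi(x)<\infty$.

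The remaining $s\sim Q$ have $\|sx\|>1/(4Q)$. Splitting the values of $\|sx\|$ dyadically and using \eqref{P}, we find that $\sum\|sx\|^{-1}\ll Q\log2Q$ over these $s$. Also $V(t)\ll t(\log2Q)^{d-2}+Q^{-2}$ for all $t>0$. So they contribute
$$\ll Q\psi(Q)(\log2Q)^{d-1}+Q^{-1},$$
which is summable over $Q=2^j$.
\end{proof}

We keep the notation $\delta,\omega$ of \S2, and $Q=2^j$.

\begin{proof}[Proof of Theorem 4.1(i)]
Let $\theta$ be as in the Main Lemma and put $c:=\min(1,Q\psi(2Q))$. Suppose that $j$ is large and $c\ge Q^{-\theta/4}$. Let $R_j$ consist of the vectors $\frac1{2Q}(\e_1,\dots,\e_d)$, where $\e_1,\dots,\e_{d-1}$ are powers of $2$ in $[Q^{-1/d-\theta/(2d)},Q^{-1/d}]$ and $\e_d$ is defined by $\e_1\cdots\e_d=c/Q$. For all other $j$ let $R_j=\emptyset$.

The entries are balanced at $Q$ and the boxes are disjoint. When $R_j\ne\emptyset$ we have $\#R_j\asymp j^{d-1}$ and $c_j\asymp cj^{d-1}$. Hence $\sum c_j=\infty$. Finally, $\prod_i(qr_i)\le\psi(2Q)\le\psi(q)$ for $q\sim Q$ and $r\in R_j$. So the Main Lemma gives the result.
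\end{proof}

\begin{proof}[Proof of Theorem 4.1(ii)]
The set of $x$ with $\|nx\|<n^{-2}$ infinitely often has Hausdorff dimension at most $\frac23$. Hence $\|nx\|\gg n^{-2}$ for $\mu_i$-a.e. $x$.

\smallskip
{\it The inclusion $\supseteq$.} By symmetry it suffices to treat $i=1$. Let the $\nu_l$ be normalized $\delta$-Frostman restrictions of the $\mu_l$. By Lemma 3.4, $\nu_1$-a.e. $x$ satisfies the hypotheses on $x$ in Lemma 3.5. For large $k$ we have $q_k\in\mathcal N$ and $\|q_kx\|<1/q_{k+1}$. So if $T_\psi(x)=\infty$, that lemma applies with $t_q=\psi(q)/\|qx\|$. It shows that $(x,y)\in W_d^\times(\psi)$ for a.e. $y$. Now use Fubini's theorem.

\smallskip
{\it The inclusion $\subseteq$.} Put $\Psi(q):=\max(\psi(q),q^{-5})$. By Lemma 4.2 and the bound $\|nx\|\gg n^{-2}$, we have $S_\Psi(x)<\infty$ for $\mu_i$-a.e. $x$ with $T_\psi(x)<\infty$. Let $\nu_i$ be a $\delta$-Frostman restriction of $\mu_i$ to a set on which $S_\Psi$ is bounded, and let $\nu$ be the product of the $\nu_i$. It suffices to prove that
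$$\sum_q\nu\big(\|qx_1\|\cdots\|qx_d\|<\Psi(q)\big)<\infty.$$

Let $q\sim Q$ be large, so that $\Psi(q)\le1/q$. Let $\mathcal E(q)$ be the set of $\e\in\{1,\frac12,\frac14,\dots\}^d$ with
$$\Psi(q)\le\e_1\cdots\e_d\le2^d\Psi(q).$$
If $\prod_i\|qx_i\|<\Psi(q)$, then some $\e\in\mathcal E(q)$ has $\|qx_i\|<\e_i$ for all $i$. So, with $r_i:=\e_i/Q$, the $q$-th term of our series is at most
$$\sum_{\e\in\mathcal E(q)}\prod_i\int f^+_{q,r_i}\,d\nu_i=\sum_{\e\in\mathcal E(q)}\prod_i\big(m_i(q)+E_i(q)\big),$$
in the notation of Lemma 2.2. We expand the product.

Consider first a term containing at least two of the $E_i$, for a fixed $\e$. Apply Cauchy--Schwarz to two of these factors, and bound each other factor by $\min(1,Qr_l^\delta)\le(Qr_l^\delta)^{1/2}$. The sum over $q\sim Q$ of the modulus of the term is then
$$\lesssim\prod_i(Qr_i^\delta)^{1/2}=\big(Q^{d(1-\delta)}(\e_1\cdots\e_d)^\delta\big)^{1/2}\ll Q^{-d\omega/2}.$$
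Only $O((\log Q)^d)$ vectors $\e$ occur for $q\sim Q$. So these terms have a finite total.

The terms containing at most one of the $E_i$ add up to at most
$$\sum_i(m_i+E_i)\prod_{l\ne i}m_l\ll\sum_i\nu_i(\|qx\|\le4\e_i)\prod_{l\ne i}\e_l.$$
Fix $i$ and $\e_i$, noting that $\e_i\ge\Psi(q)$. The sum of $\prod_{l\ne i}\e_l$ over the corresponding $\e\in\mathcal E(q)$ is $O(V(\Psi(q)/\e_i))$. By \eqref{V}, summing this over the dyadic $\e_i\ge\max(\Psi(q),\|qx\|/4)$ gives $O(V(\Psi(q)/\|qx\|))$. Hence the total of these terms, over all $q$, is
$$\ll\sum_i\int S_\Psi\,d\nu_i<\infty.\qedhere$$
\end{proof}

\subsection*{Weak Renyi measures}
The next result is the multiplicative counterpart of \cite[Theorem 5.1]{AN}. The zero-one argument is adapted from that paper. No doubling condition is needed.

\begin{stm}{4.3 Corollary}
Let $d\geq2$, let $\mu_1,\dots,\mu_d$ be ergodic, weak Renyi measures with $\dim\mu_i>\frac d{d+1}$, and let $q\psi(q)$ be non-increasing. Then $W_d^\times(\psi)$ has product measure $0$ or $1$ according as
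$$\Gamma(\psi)+\sum_{i=1}^d\sum_{q\ge1}\frac1q\,\E_{\mu_i}\big(V(q\psi(q)\,a)\big)$$
is finite or infinite.
\end{stm}

For $d=2$ we have $\E_{\mu_i}V(ca)=cL_i(1/c)$, which gives the series stated in \S1.

\begin{proof}
Fix $i$. By Theorem 4.1, it suffices to show that $T_\psi$ is $\mu_i$-a.s. finite or a.s. infinite according as the $i$-th series converges or diverges.

First, $\E_{\mu_i}(\log a)<\infty$. Otherwise, for every $K$, the continued fraction cylinders $I_n$ of a.e. point would eventually have length at most $e^{-Kn}$. For $\frac12<s<s'$, the sum of $|I_n|^{s'}$ over such cylinders of order $n$ is at most $\zeta(2s)^ne^{-Kn(s'-s)}$. This is summable in $n$ for large $K$, which would force $\dim\mu_i\le\frac12$.

It follows that there are $\kappa_2>\kappa_1>1$ such that, a.s., $\kappa_1^k\le q_k\le\kappa_2^k$ for large $k$. Put $c(t):=\lfloor t\rfloor\psi(\lfloor t\rfloor)$, and for $\kappa>1$ let
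$$Y_\kappa:=\sum_{k\ge1}V\big(c(\kappa^k)a_{k+1}\big).$$
Since $a_{k+1}q_k\le q_{k+1}\le2a_{k+1}q_k$, we have a.s.
$$Y_{\kappa_1}<\infty\ \Longrightarrow\ T_\psi<\infty\ \Longrightarrow\ Y_{\kappa_2}<\infty.$$
By condensation, for any $\kappa>1$, $\E Y_\kappa<\infty$ if and only if the $i$-th series converges. This settles the convergent case.

Suppose that $\E Y_\kappa=\infty$. The summands $X_k$ of $Y_\kappa$ lie in $[0,1]$, and the weak Renyi property gives $\E(X_kX_l)\ll\E X_k\,\E X_l$ for $k\ne l$. By \eqref{BC}, the event $[Y_\kappa=\infty]$ has positive measure. As $c$ is non-increasing, $Y_\kappa\circ G\ge Y_\kappa-1$. By ergodicity the event has measure $1$.
\end{proof}

\subsection*{Frostman, Gauss-invariant measures}

\begin{stm}{4.4 Corollary}
Let $d\geq2$ and let $\mu_1,\dots,\mu_d\in\PI$ be $G$-invariant and $\delta$-Frostman with $\delta>\frac d{d+1}$. Then their product is Khinchin. If $q\psi(q)$ is non-increasing, it gives $W_d^\times(\psi)$ measure $0$ or $1$ according as $\Gamma(\psi)$ is finite or infinite.
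\end{stm}

\noindent{\bf Remark}\ \ The corollary covers the Ahlfors-regular invariant measures of \cite{FSU} and \cite[\S5]{AN}, once their dimension $\delta$ exceeds $\frac d{d+1}$. On the line, the Khinchin series of such a measure is $\sum\psi(q)^\delta q^{\delta-1}$. For its $d$-th power, the series are those of Lebesgue measure.

With $d=2$ it also covers the invariant measure of maximal dimension on the numbers with partial quotients in $\{1,2,3\}$, for which $\delta=0.705\ldots$ (\cite{J}). Here both coordinates are always badly approximable.

\begin{proof}
By Theorems 2.1 and 4.1, we need only show that $\Gamma(\psi)<\infty$ implies $T_\psi<\infty$ $\mu_i$-a.s. Fix $\frac12<s<\delta$. We have $V(t)\ll t^s$ and $\mu_i(a\ge n)\ll n^{-\delta}$. Hence $\E V(ca)\ll c^s$ for $c>0$.

Use the notation of the previous proof with $\kappa=2^{1/4}$, so that $q_k\ge\kappa^k$ for $k\ge2$. Since $\Gamma(\psi)<\infty$, condensation gives $\sum_kk\,c(\kappa^k)<\infty$. By invariance and H\"older's inequality,
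$$\E Y_\kappa\ll\sum_kc(\kappa^k)^s\le\Big(\sum_kk\,c(\kappa^k)\Big)^s\Big(\sum_kk^{-\frac s{1-s}}\Big)^{1-s}<\infty.$$
So $Y_\kappa$, and with it $T_\psi$, is a.s. finite.
\end{proof}

\end{document}
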